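\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\hT}{\widehat{\mathbf{T}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\JK}{JK}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
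\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\title{Nekrasov's residue formula for sheaves on compact toric surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Nekrasov's conjecture in every rank: equivariant integrals over moduli spaces of stable sheaves on a compact toric surface are sums of Jeffrey-Kirwan residues of products of instanton partition functions.

When there are strictly semistable sheaves we show that the sum is still finite and has a nonequivariant limit. For the theory with adjoint matter, adding residues at the mass poles gives the rational refined Vafa-Witten invariants. This proves a rank two formula proposed by Khlaif, Pioline and Tanzini and extends it to all ranks.
\end{abstract}
\maketitle
\tableofcontents

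\section{Introduction.}
In \cite{Nekrasov}, Nekrasov conjectured that the gauge theory partition function of a compact toric surface $S$ can be glued from those of its affine charts. One should multiply the instanton partition functions of the charts, sum over the fluxes $p$ and integrate over the Coulomb parameters $a$ along a suitable contour:
\begin{align*}
\int_M \Phi = \sum_p \oint da \prod_\ell Z^{\C^2}_\ell(a,p).
\end{align*}
Here $M$ is a moduli space of stable sheaves on $S$. In rank two, G\"ottsche, Nakajima and Yoshioka \cite{GNY} proved a formula of this kind for wall-crossing terms and treated $\PP^2$ by direct localization. A rank two contour was proposed in \cite{BBRT, BFMRST}. For arbitrary rank, Bonelli, Bykov, Sysoeva and Tanzini \cite{BBST} have recently given a path integral argument, based on Klyachko's filtrations, which identifies the contour with a \textit{Jeffrey-Kirwan residue}.

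That argument assumes that there are no strictly semistable sheaves. When there are, the existence of the nonequivariant limit is observed in \cite{BBST} in examples. For Vafa-Witten theory the same residues then give the wrong answer \cite{KPT1}. Khlaif, Pioline and Tanzini \cite{KPT2} propose to correct it by residues at \textit{mass poles}, and they test this at low instanton number in ranks two and three.

The aim of this work is to prove such formulae. We fix
\begin{enumerate}
\item a smooth projective toric surface $S$, with torus $\bT$ and equivariant parameters $\epsilon_1,\epsilon_2$,
\item an ample divisor $J$, used to define slope stability,
\item a Chern character $\alpha$ of rank $r\geq 1$, and
\item a generic vector $\theta\in\R^r$ with sum zero, used to break ties in the residue.
\end{enumerate}
To every direct sum $E$ of equivariant sheaves of rank one we attach a function $Z_E(a)$, which is one term of Nekrasov's product, and a vector $\xi(E,\theta)$ recording the slopes of the summands. The residue sum is
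\begin{align*}
\sZ_\theta(\alpha,\Phi)=\sum_E \JK\big(\Phi\, Z_E,\ \xi(E,\theta)\big).
\end{align*}
It is taken over finite groups of terms that we call \textit{types}. It comes in a Donaldson version (D) and a Vafa-Witten version (VW), and the latter includes mass poles. All the definitions are in section \ref{practice}.

\begin{theorem}\label{thmD}
In the theory \textup{(D)}, let $\Phi$ be a normalized tautological class. Only finitely many types contribute to the residue sum, and
\begin{align*}
\sZ_\theta(\alpha,\Phi)\in\Q[\epsilon_1,\epsilon_2].
\end{align*}
If every semistable sheaf of class $\alpha$ is stable and $M$ is their moduli space, then
\begin{align*}
\int_M\Phi=\frac{1}{r!}\,\sZ_\theta(\alpha,\Phi).
\end{align*}
\end{theorem}

\begin{theorem}\label{thmVW}
In the theory \textup{(VW)}, assume that $J$ is generic for $\alpha$ or proportional to $-K_S$. Only finitely many types contribute to the residue sum, and the rational refined Vafa-Witten invariant is
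\begin{align*}
\overline\Omega(\alpha)=\frac{1}{r!}\,\sZ_\theta(\alpha,1).
\end{align*}
In particular the sum does not depend on $\epsilon_1,\epsilon_2$ or $\theta$.
\end{theorem}

\begin{rem}
The contributing types lie in a finite set independent of $\Phi$. Hence theorem \ref{thmD} applies degree by degree to power series $\Phi$, and by Riemann-Roch it computes K-theoretic Donaldson invariants and elliptic genera of $M$.
\end{rem}

\begin{rem}
With strictly semistable sheaves, the polynomial of theorem \ref{thmD} is determined recursively by integrals over spaces of stable pairs, see (\ref{pairs}) and (\ref{jumpD}). We do not claim that it is independent of $\theta$. In rank two, theorem \ref{thmVW} is the formula of \cite{KPT2}. We have not compared our poles one by one with those used there in rank three.
\end{rem}

The use of the space of all bifiltrations, stable or not, is due to \cite{BBST}. The technique of combining torus localization, Martin's formula and an abelian residue formula on each fixed component appears in \cite{Ontani}, for quotients of linear spaces. Controlling semistable sheaves through pairs is the method of \cite{Mochizuki, JoyceSong}. What makes these tools apply here is that a section of the sheaf can be treated as one more Coulomb parameter. Walls can then be crossed on the residues themselves, and the infinite sum over equivariant structures becomes the residue theorem in one variable.

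The paper is organized as follows:
\begin{itemize}
\item In section \ref{practice} we define all the terms in the formulae.
\item In section \ref{sheaves} we embed the spaces of equivariant sheaves in smooth projective varieties.
\item In section \ref{prelim} we collect what we need about residues.
\item In section \ref{sums} we relate the residue sums to stable pairs and prove the two theorems.
\item In section \ref{examples} we work out the case of rank two.
\end{itemize}

\section*{Notation.}
\textbf{The surface.} We work over $\C$. The invariant curves $D_\ell$ of $S$ are ordered cyclically, and $U_\ell\simeq\C^2$ is the chart around $x_\ell=D_\ell\cap D_{\ell+1}$.

\textbf{Sheaves.} The \textit{class} of a sheaf is its nonequivariant Chern character. Semistable means torsion free and semistable for the slope $\mu(E)=c_1(E)\cdot J/\rk E$. We put $\mu:=\mu(\alpha)$. Since $K_S\cdot J<0$, Serre duality gives
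\begin{align}\label{ext2}
\Ext^2(E,F)=0\qquad\text{for } E,F \text{ semistable of slope }\mu.
\end{align}
Let $\cC$ be the set of classes $\beta$ such that each of $\beta$ and $\alpha-\beta$ is zero or the class of a semistable sheaf of slope $\mu$. It is finite, by the Bogomolov inequality and the Hodge index theorem. If $\beta',\beta''$ are classes of such sheaves and $\beta'+\beta''\in\cC$, then $\beta',\beta''\in\cC$.

\textbf{Characters.} We write $\chi(E,F)=\sum(-1)^i\Ext^i(E,F)$ and $\chi(E)=\chi(\cO_S,E)$. According to the context these are integers, virtual representations or virtual bundles on the base of a family. A superscript $\bT$ denotes the invariant part. For a vector $\xi$ and a set of indices $I$ we put $\xi(I):=\sum_{i\in I}\xi_i$.

\section{The formulae in practice.}\label{practice}
\subsection{The integrand.}
We treat two theories in parallel. Each has a torus $\hT$, a constant $c$ and a weight $\w$, defined on virtual representations $V=\sum n_we^w$ with $n_0=0$:
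\begin{align*}
\text{(D)}\quad &\hT=\bT, && c=1, && \w(V)=\prod_w w^{-n_w},\\
\text{(VW)}\quad &\hT=\bT\times\C^\ast, && c=1-y, && \w(V)=\prod_w\left(\frac{1-ye^{-w}}{1-e^{-w}}\right)^{n_w}.
\end{align*}
The extra $\C^\ast$ acts trivially on $S$ and $y=e^m$ is its basic character. Let $\mathbb K$ be the field of meromorphic functions of $\epsilon_1,\epsilon_2,m$.

\begin{definition}
A \textit{split sheaf} is an ordered tuple $E=(E_1,\dots,E_r)$ with
\begin{align*}
E_i=\mathcal I_i\Big(\sum_\ell p_{i\ell}D_\ell\Big)\otimes y^{d_i}.
\end{align*}
Here $\mathcal I_i$ is an invariant ideal of finite colength, $p_{i\ell},d_i\in\Z$, and the $\bT$-action is inherited from the function field of $S$. In the theory (D) all the $d_i$ are zero. Write $\bigoplus_iE_i=\bigoplus_nE^{(n)}y^n$. We call $E$ \textit{balanced} if every nonzero $E^{(n)}$ has slope $\mu$. The \textit{type} of $E$ consists of the vector $d$ and of the $\bT$-characters of all the spaces $H^0(U_\ell,E^{(n)})$.
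\end{definition}

A type contains finitely many split sheaves, all of the same class. Their fluxes $p_{i\ell}$ differ by permutations of $i$, one for each $\ell$. So the grouping by types refines the grouping by Weyl orbits of fluxes used in physics. The characters of $\hT$ act freely on types by twisting. From now on all types are balanced.

Set $E^a:=\bigoplus_iE_ie^{a_i}$ and
\begin{align*}
Z_E:=c^{1-r}\,\w\big(r-\chi(E^a,E^a)\big).
\end{align*}
This is well defined: the terms not involving $a$ are tangent spaces to Hilbert schemes at isolated fixed points.

\begin{rem}
Suppose $d=0$ and let $L_i$ be the double dual of $E_i$. Then
\begin{align*}
r-\chi(E^a,E^a)=-\sum_{i\neq j}\chi(L_i,L_j)e^{a_j-a_i}+\sum_\ell\big(\chi_{U_\ell}(L^a,L^a)-\chi_{U_\ell}(E^a,E^a)\big).
\end{align*}
The first sum gives the perturbative factor. The $\ell^{th}$ term of the second is the tangent space to the framed instanton moduli space, with Coulomb parameters $a_i+c_1(L_i)|_{x_\ell}$ \cite{GNY}. Summing over the ideals at fixed flux therefore gives Nekrasov's product. Taking $d\neq0$ amounts to expanding the same function around the mass pole $e^{a_i}=y^{d_i}$.
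\end{rem}

A \textit{tautological class} is a polynomial $\Phi(\cE)$, with coefficients in $\Q[\epsilon_1,\epsilon_2]$, in the classes $\int_S\sigma\ch_n(\cE)$ with $\sigma\in H^\ast_\bT(S)$. An example is $v(\cE):=c_1(\cE)|_{x_1}/\rk\cE$. A class is \textit{normalized} if it has the form $\Phi(\cE e^{-v})$. Normalized classes are insensitive to twisting $\cE$, so they make sense on $M$. By the K\"unneth decomposition of the diagonal of $S$, they include the Donaldson classes and the Chern classes of $\chi(\cE,\cE)$.

\subsection{The residue.}
Let $I$ be a totally ordered finite set. The \textit{positive roots} are the forms $a_j-a_i$ with $j\succ i$. A vector $\xi\in\R^I$ with $\xi(I)=0$, identified with $\sum\xi_ia_i$, is \textit{regular} if $\xi(I')\neq0$ for all nonempty $I'\subsetneq I$. Consider fractions whose numerator is a power series over $\mathbb K$ in the roots and whose denominator is a product of roots. By \cite{BrionVergne}, there is a unique linear functional $\JK(-,\xi)$ on these such that
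\begin{enumerate}
\item it only sees the homogeneous part of degree $1-|I|$,
\item it kills fractions whose denominators do not span the space of roots, and
\item if the positive roots $\rho_1,\dots,\rho_{|I|-1}$ form a basis, its value on $1/\prod\rho_i$ is $1$ when $\xi$ lies in their cone and $0$ otherwise.
\end{enumerate}
For a split sheaf we order the indices by $d_i$, breaking ties by $i$. Given a regular $\theta$, put
\begin{align}\label{xi}
\xi(E,\theta):=\sum_i\big(\mu-\mu(E_i)+\delta\theta_i\big)a_i,\qquad 0<\delta\ll1.
\end{align}
The residue sum is
\begin{align*}
\sZ_\theta(\alpha,\Phi):=\sum_{[\gamma]}\ \sum_{E\in\gamma}\JK\big(\Phi(E^a)Z_E,\ \xi(E,\theta)\big),
\end{align*}
where $[\gamma]$ runs over the types of class $\alpha$ up to twisting.

\subsection{The Vafa-Witten invariants.}\label{VWdef}
The precise hypothesis of theorem \ref{thmVW} is that $K_S\cdot c_1(\beta)/\rk\beta$ is the same for all nonzero $\beta\in\cC$. It holds if $J$ lies on no wall for $\alpha$, and also if $J$ is proportional to $-K_S$. By Riemann-Roch the Euler form is then symmetric on $\cC$. So we have a commutative $\Q(y)$-algebra with basis $x^\beta$, $\beta\in\cC$, and product
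\begin{align*}
x^\beta x^{\beta'}=y^{-\chi(\beta,\beta')}x^{\beta+\beta'},
\end{align*}
read as zero if $\beta+\beta'\notin\cC$. Let $[-]$ be the motivic invariant of stacks given by $[X]=\chi(X,\Lambda_{-y}\Omega_X)$ on smooth projective varieties, so that $[\mathbb A^1]=y$. Let $\mathfrak M_\beta$ be the stack of semistable sheaves of class $\beta$. The invariants $\overline\Omega$ are defined by
\begin{align}\label{defOmega}
\sum_{\beta\in\cC}[\mathfrak M_\beta]\,x^\beta=\exp\Big(\sum_{\beta\neq0}\frac{\overline\Omega(\beta)}{y-1}\,x^\beta\Big),
\end{align}
with $\overline\Omega(\alpha)=0$ if $\mathfrak M_\alpha$ is empty. Up to the usual normalizing power of $-y^{1/2}$ they are the rational invariants of \cite{Joyce, Manschot}. Gieseker stability gives the same numbers, because Harder-Narasimhan filtrations factor the left hand side and the algebra is commutative.

\section{Equivariant sheaves and their parameter spaces.}\label{sheaves}
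\subsection{A smooth ambient variety.}
Fix a type $\gamma$, at first with $d=0$, and let $G=GL_r$ with diagonal torus $T$. Let $\cK$ be the direct image on $S$ of the structure sheaf of the open orbit. An equivariant torsion free sheaf, together with a basis of its invariant sections on the open orbit, is an equivariant coherent subsheaf $E\subset\cK^r$ of rank $r$. If $z_1,z_2$ are the coordinates of $U_\ell$ vanishing on $D_\ell,D_{\ell+1}$, then
\begin{align*}
H^0(U_\ell,E)=\bigoplus_{j,k\in\Z}E^\ell(j,k)\,z_1^jz_2^k
\end{align*}
for an increasing bifiltration $E^\ell(j,k)$ of $\C^r$. Conversely, bifiltrations glue to a sheaf exactly when $E^{\ell-1}(\infty,j)=E^\ell(j,\infty)$ for all $\ell$ and $j$ \cite{Klyachko, Kool}. The type prescribes the dimensions of all these subspaces.

Let $Q_\ell$ be the scheme of bifiltrations on $U_\ell$ with the prescribed dimensions. It is closed in a finite product of Grassmannians. Let $B_\ell$ be the flag variety containing $E^\ell(\bullet,\infty)$, and put
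\begin{align*}
Y:=\prod_\ell Q_\ell,\qquad B:=\prod_\ell B_\ell.
\end{align*}
The two sides of the gluing condition define a map $b:Y\to B\times B$. The preimage $X_\gamma$ of the diagonal carries a flat equivariant family $\cE$. Its $T$-fixed points are the split sheaves of type $\gamma$.

\begin{lem}\label{smooth}
The variety $Y$ is smooth. At a split sheaf we have
\begin{align*}
T_Y-T_B=\mathfrak g-\chi(E^a,E^a)^\bT.
\end{align*}
The map $b$ is transverse to the diagonal at every semistable sheaf.
\end{lem}
\begin{proof}
The tangent and obstruction spaces of $Q_\ell$ are $\Ext^i_{U_\ell}(E,\cK^r/E)^\bT$ for $i=0,1$. Since $E$ is free on the open orbit, $\Ext^\bullet(E,\cK^r)^\bT$ is $\mathfrak g$ in degree zero, on any invariant open set. So the obstruction space is $\Ext^2_{U_\ell}(E,E)^\bT$. This vanishes because a torsion free module on $\C^2$ has projective dimension at most one. The same exact sequence gives
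\begin{align*}
T_{Q_\ell}=\mathfrak g-\chi_{U_\ell}(E,E)^\bT,\qquad T_{B_\ell}=\mathfrak g-\chi_{U_{\ell-1}\cap U_\ell}(E,E)^\bT.
\end{align*}
The Mayer-Vietoris complex of the fan gives
\begin{align*}
\chi(E,E)^\bT=\sum_\ell\chi_{U_\ell}(E,E)^\bT-\sum_\ell\chi_{U_{\ell-1}\cap U_\ell}(E,E)^\bT+\mathfrak g.
\end{align*}
These identities hold at every point of $X_\gamma$, equivariantly at the fixed ones, and the formula follows. Finally, the tangent space $\Hom_S(E,\cK^r/E)^\bT$ of $X_\gamma$ has dimension $\dim T_Y-\dim T_B+\dim\Ext^2(E,E)^\bT$. Transversality follows from (\ref{ext2}).
\end{proof}

For general $d$, split $\C^r=\bigoplus_n\C^{r_n}$ according to the values of $d$. We define $G,Y,B,X_\gamma$ as the products of the objects attached to the pieces $E^{(n)}$, and put $\cE=\bigoplus\cE^{(n)}y^n$. The lemma holds with $\hT$ in place of $\bT$. Let $X_\gamma^{ss}$ be the open set where all the pieces are semistable.

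The pullback of the class of the diagonal is supported on $X_\gamma$. Multiplying by it gives a map $\iota_\ast:H_G^\ast(X_\gamma)\to H^\ast_G(Y)$, compatible with restriction to invariant open sets. At a $T$-fixed point $F\in Y$,
\begin{align}\label{gysin}
(\iota_\ast A)|_F=\begin{cases}A|_F\,e(T_B)&\text{if }F\in X_\gamma,\\0&\text{otherwise.}\end{cases}
\end{align}

\subsection{The moment map.}
Given a point of $Y$, write $E^\ell(j):=E^\ell(j,\infty)$. For a graded subspace $W\subset\C^r$ put
\begin{align*}
\deg W:=\sum_\ell(J\cdot D_\ell)\sum_j\big(\dim (W\cap E^\ell(j))-1_{j\geq0}\dim W\big).
\end{align*}
On $X_\gamma$ this is the degree of the saturated subsheaf $E\cap(W\otimes\cK)$. With $\pr$ denoting orthogonal projection, the Hermitian matrix
\begin{align*}
\Psi_Y:=\sum_\ell(J\cdot D_\ell)\sum_j\big(\pr_{E^\ell(j)}-1_{j\geq0}\big)-\mu
\end{align*}
is a moment map for a semipositive form pulled back from $B$. It is traceless on each $\C^{r_n}$, since $\gamma$ is balanced. At a split sheaf it is diagonal with entries $\mu(E_i)-\mu$. From $\tr(\pr_W\pr_{W'})\geq\dim (W\cap W')$ we obtain
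\begin{align}\label{trace}
\tr(\pr_W\Psi_Y)\geq\deg W-\mu\dim W.
\end{align}

\section{Preliminaries on residues and abelianization.}\label{prelim}
\subsection{The jump of a residue.}
Let $I=I'\sqcup I''$. Given a fraction $f$, replace $a_i$ by $a_i+u$ for $i\in I'$ and expand the denominators containing $u$ in powers of $u^{-1}$. Let $\Res_uf$ be the coefficient of $u^{-1}$. It depends only on the differences within $I'$ and within $I''$. For meromorphic $f$ it is the sum of the residues at those poles in $u$ which tend to $0$ with $a$. The following is a special case of the wall-crossing formula in \cite{BoysalVergne}.

\begin{lem}\label{jumpJK}
Let $\xi$ lie on the wall $\xi(I')=0$ and on no other. Let $\xi^\pm$ be nearby vectors with $\pm\xi^\pm(I')>0$. Then
\begin{align*}
\JK(f,\xi^+)-\JK(f,\xi^-)=\big(\JK(-,\xi|_{I'})\otimes\JK(-,\xi|_{I''})\big)(\Res_uf).
\end{align*}
\end{lem}
\begin{proof}
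Both sides only see degree $1-|I|$. In that degree the fractions appearing in conditions (2) and (3) span everything \cite{BrionVergne}. Think of a denominator as a graph on $I$.

If the graph is disconnected, then either no edge joins $I'$ to $I''$, or its restriction to $I'$ or to $I''$ is disconnected. In each case both sides vanish. For a tree with at least two edges joining $I'$ to $I''$, the cone has no facet on the wall and $f=O(u^{-2})$, so again both sides vanish. A tree with one such edge $\pm(a_i-a_j)$, $i\in I'$, restricts to trees on $I'$ and $I''$. Both sides are then $\pm1$ if $\xi$ lies in the product of the two cones, and zero otherwise.
\end{proof}

\subsection{Integrals over quotients.}
Let $Y$ be a smooth projective variety with an action of $T=(\C^\ast)^I/\C^\ast$. Assume that the stabilizers are connected, that the fixed points are isolated and that the tangent weights there are roots. Let $V$ be a representation whose weights are positive roots. Choose an invariant K\"ahler form on $Y$ and write the moment map of $Y\times V$ as $\psi+\sum_w|z_w|^2w$.

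\begin{theorem}[Jeffrey-Kirwan \cite{JeffreyKirwan}, see also \cite{BrionVergne}]\label{JKthm}
If $\xi-\psi(F)$ is regular for all $F\in Y^T$, then for $A\in H^\ast_T(Y)$
\begin{align*}
\int_{(Y\times V)\git_\xi T}A=\sum_{F\in Y^T}\JK\left(\frac{A|_F}{e(T_FY)\,e(V)},\ \xi-\psi(F)\right).
\end{align*}
\end{theorem}
The usual statement has $V=0$. To include $V$, compactify each coordinate to a $\PP^1$ of large area. At the new fixed points $\xi-\psi$ is outside the cone of positive roots, so they contribute nothing.

Suppose that the action extends to a connected reductive group $G$ with maximal torus $T$, Weyl group $\mathcal W$ and moment map $\Psi$.

\begin{theorem}[Martin \cite{Martin}]\label{Martin}
Assume that $\xi$ is central and that the compact forms of $G$ and $T$ act freely on their respective level sets. Then for $A\in H^\ast_G(Y\times V)$
\begin{align*}
\int_{(Y\times V)\git_\xi T}A\,e(\mathfrak g/\mathfrak t)=|\mathcal W|\int_{(Y\times V)\git_\xi G}A.
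\end{align*}
\end{theorem}

At a level which is not central we use the following substitute.

\begin{lem}\label{vanishing}
Let $\xi$ be as in theorem \ref{JKthm}. If $A$ vanishes on an invariant open set containing $\Psi^{-1}(\xi)$, then $\int_{(Y\times V)\git_\xi T}A\,e(\mathfrak g/\mathfrak t)=0$.
\end{lem}
\begin{proof}
The off-diagonal part of $\Psi$ is a smooth section, over the abelian quotient, of the sum $\mathfrak n$ of the positive root bundles. So the factor $e(\mathfrak n)$ of $e(\mathfrak g/\mathfrak t)$ is supported on the image of $\Psi^{-1}(\xi)$, near which $A$ vanishes.
\end{proof}

\section{Residue sums.}\label{sums}
Neither theorem is affected by tensoring with an equivariant line bundle. By boundedness \cite{HuybrechtsLehn} we may therefore assume that every nonzero semistable sheaf with class in $\cC$ satisfies
\begin{align}\label{acyclic}
H^1(E)=H^2(E)=0,\qquad H^0(E)\neq0.
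\end{align}
In this section $r$ denotes the rank of the type under consideration.

\subsection{Framed sums.}
We add a smallest index $0$, set $a_0=0$, and define
\begin{align*}
Z^+_E:=c^{-r}\,\w\big(r-\chi(E^a,E^a)+\chi(E^a)\big).
\end{align*}
In rank zero this is $1$. A \textit{framed parameter} is a vector $\eta\in\R^r$ with $\eta(I)\neq0$ for all nonempty $I\subset\{1,\dots,r\}$. It is \textit{positive} if all the $\eta_i$ are. Formula (\ref{xi}) defines a regular vector $\xi(E,\eta)$ for the index set $\{0,\dots,r\}$.

For a type $\gamma$ and a class $A\in\cH_\gamma:=\prod_nH^n_G(X_\gamma;\mathbb K)$ put
\begin{align*}
\langle A\rangle^+_{\gamma,\eta}:=\sum_{E\in\gamma}\JK\big(A|_EZ^+_E,\xi(E,\eta)\big),\qquad
\langle A\rangle_{\gamma,\theta}:=\sum_{E\in\gamma}\JK\big(A|_EZ_E,\xi(E,\theta)\big).
\end{align*}
In the second, \textit{unframed}, functional $A$ is required to come from $G/\C^\ast$. For any tautological $\Phi$ we set $\sZ^+_\eta(\beta,\Phi):=\sum_\gamma\langle\Phi\rangle^+_{\gamma,\eta}$. Here $\gamma$ runs over all types of class $\beta$, not only up to twisting.

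\subsection{The sum over a type as an integral.}
We describe the framed case. For the unframed one, omit the terms involving $\chi(\cE)$ or $\chi(\cE^{(n)})$ and the summands $\C^{r_0},\C^{r_1}$ below, and divide the groups by the scalars.

Let $\cT=\chi(\cE)-\chi(\cE,\cE)$. Put $\widehat\cT=\cT$ in (D) and $\widehat\cT=(1-y^{-1})\cT$ in (VW). By lemma \ref{smooth}, the $\hT$-fixed part of $\widehat\cT$ at a split sheaf is $T_Y-T_B-\mathfrak g+R$, where
\begin{align*}
R:=\chi(\cE^{(0)})^\bT-\chi(\cE^{(1)})^\bT+\sum_n\chi(\cE^{(n)},\cE^{(n+1)})^\bT.
\end{align*}
Let $\upsilon\in\cH_\gamma$ be the inverse Euler class of the moving part of $\widehat\cT$, multiplied in (VW) by the Todd class of $\widehat\cT$. Then
\begin{align*}
Z_E^+=\left.\upsilon\,\frac{e(T_B)\,e(\mathfrak g/\mathfrak t)}{e(T_Y)\,e(R)}\right|_E.
\end{align*}
Consider the representation
\begin{align*}
V:=\Big(\C^{r_0}\oplus\C^{r_1}\oplus\bigoplus_n\Hom(\C^{r_n},\C^{r_{n+1}})\Big)^{\oplus N}.
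\end{align*}
Its points are collections of vectors $s$ and maps $\phi$, and its weights are positive roots. For large $N$, the class $V-R$ is an honest representation at each split sheaf of type $\gamma$. Its top Chern class therefore restricts there to $e(V)/e(R)$.

Make the form on $Y$ K\"ahler by adding $\delta'$ times the Pl\"ucker form, with $0<\delta'\ll\delta$. This changes no residue, and the moment map of $Y\times V$ becomes
\begin{align*}
\Psi=\Psi_Y+\sum ss^\ast+\sum[\phi,\phi^\ast]+O(\delta').
\end{align*}
Since $Y$ lies in a product of Grassmannians, theorem \ref{JKthm} applies. Together with (\ref{gysin}) it gives
\begin{align}\label{integral}
\langle A\rangle^+_{\gamma,\eta}=\int_{(Y\times V)\git_{\delta\eta}T}\iota_\ast\big(A\,\upsilon\,c_{\mathrm{top}}(V-R)\big)\,e(\mathfrak g/\mathfrak t).
\end{align}

\begin{lem}\label{level}
Every point of $\Psi^{-1}(\delta\eta)$ satisfies
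\begin{itemize}
\item[(S1)] $\deg W\leq\mu\dim W$ for all graded $W\subset\C^r$.
\end{itemize}
The same holds in the unframed case. If $\eta$ is positive, every point also satisfies
\begin{itemize}
\item[(S2)] $\deg W<\mu\dim W$ for all graded $W\subsetneq\C^r$ which contain all the vectors $s$ and are preserved by all the maps $\phi$.
\end{itemize}
Both conditions are open and $G$-invariant.
\end{lem}
\begin{proof}
Take the trace of $\Psi=\delta\eta$ on $\bigoplus_{n\geq k}\C^{r_n}$ for each $k$. This shows that every $|s|^2$ and $|\phi|^2$ is $O(\delta)$, and hence so is $\Psi_Y$. The right hand side of (\ref{trace}) lies in $\frac1r\Z$, so (S1) follows.

Let $W$ be as in (S2). On $W^\perp$ the terms $ss^\ast$ have trace zero and the terms $[\phi,\phi^\ast]$ have nonpositive trace. If $\deg W\geq\mu\dim W$, then $\Psi_Y$ has nonpositive trace there too, by (\ref{trace}). This is impossible when $\delta\eta$ is positive definite.

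Openness holds because $\deg W$ is upper semicontinuous and Grassmannians are compact.
\end{proof}

On $X_\gamma$, condition (S1) defines $X^{ss}_\gamma$, since maximal destabilizing subsheaves are equivariant. Lemma \ref{vanishing} therefore shows that
\begin{align}\label{empty}
\text{both functionals of }\gamma\text{ vanish if }X^{ss}_\gamma=\emptyset.
\end{align}
In particular both theorems hold if $\mathfrak M_\alpha$ is empty, so we assume $\alpha\in\cC$.

\subsection{Stable pairs.}
For $0\neq\beta\in\cC$, a \textit{stable pair} is a semistable sheaf $E$ of class $\beta$ with a section $s\neq0$ lying in no subsheaf of slope $\mu$ and smaller rank. This is the stability of \cite{Wandel, Lin} for a linear polynomial with small positive leading coefficient. There are no strictly semistable pairs, so there is a fine projective moduli space $P_\beta$. Its obstruction space \cite{Lin} lies between $H^1(E)$ and $\Ext^2(E,E)$ in an exact sequence. By (\ref{ext2}) and (\ref{acyclic}), $P_\beta$ is smooth with tangent bundle $\cT$. We let $P_0$ be a point.

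In a semistable sheaf, an intersection of saturated subsheaves of slope $\mu$ is zero or again of slope $\mu$. So a nonzero section lies in a smallest one, which is equivariant if the section is invariant. Thus (S1) and (S2) express stability of equivariant pairs.

\begin{pro}\label{positive}
Let $\beta\in\cC$ and let $\eta$ be positive. The functional $\langle-\rangle^+_{\gamma,\eta}$ vanishes for all but finitely many types of class $\beta$, and
\begin{align}\label{pairs}
\sZ^+_\eta(\beta,\Phi)=r!\int_{P_\beta}\Phi\quad\text{in \textup{(D)}},\qquad
\sZ^+_\eta(\beta,1)=r!\,[P_\beta]\quad\text{in \textup{(VW)}}.
\end{align}
\end{pro}
\begin{proof}
Let $\cU\subset Y\times V$ be the open set defined by (S1) and (S2). Over $X^{ss}_\gamma$, restriction to the open orbit gives maps
\begin{align*}
H^0(\cE^{(0)})^\bT\to\C^{r_0},\qquad R\Hom(\cE^{(n)},\cE^{(n+1)})^\bT\to\Hom(\C^{r_n},\C^{r_{n+1}}).
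\end{align*}
On each fibre they are injective in degree zero. By (\ref{ext2}) and (\ref{acyclic}) their cones are vector bundles. Over $X^{ss}_\gamma$, the class $V-R$ is the sum of these cones, of the remaining summands of $V$, and of the bundle $H^0(\cE^{(1)})^\bT$.

On $X^{ss}_\gamma\times V$ the first two kinds of summand have tautological sections. Their common zeros are the triples made of a sheaf, an invariant section $s$ of $E^{(0)}$ and equivariant homomorphisms $\phi_n:E^{(n)}\to E^{(n+1)}$. As a section of the last summand we take the orthogonal projection of $\phi_0(s)$ onto it. Call $\Sigma$ the resulting section of $V-R$.

Suppose that $d\neq0$. At a zero of $\Sigma$, the subspace $W=\ker\phi_0\subset\C^{r_0}$ is proper in $\C^r$, contains $s$ and is preserved by the maps. It satisfies $\deg W=\mu\dim W$, since it comes from the kernel of a map of semistable sheaves of slope $\mu$. This violates (S2). Hence $c_{\mathrm{top}}(V-R)$ vanishes on $\cU\cap(X_\gamma\times V)$, and (\ref{integral}) is zero by lemma \ref{vanishing}.

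Suppose that $d=0$. The positive parameters form one chamber, so we may take $\eta=(1,\dots,1)$. The semistable locus of $Y\times V$ lies in $\cU$ by lemma \ref{level}. Conversely, consider a point of $\cU$ and a nontrivial one-parameter subgroup along which it has a limit. This gives a decreasing filtration $W_j$ of $\C^r$ with all the vectors in $W_0$. For $\delta'=0$ its Hilbert-Mumford weight is
\begin{align*}
\sum_j(\mu\dim W_j-\deg W_j)+\delta\sum_{j>0}\dim W_j-\delta\sum_{j\leq0}\operatorname{codim}W_j.
\end{align*}
By (S1) and (S2), each $j>0$ with $W_j\neq0$ and each $j\leq0$ with $W_j\neq\C^r$ contributes at least $\delta$. So the weight remains positive for $\delta'\ll\delta$, and $\cU$ is the stable locus. The action on it is free, because the fixed space of a nontrivial finite order element of a stabilizer would violate (S2).

We can now apply theorem \ref{Martin}. By lemma \ref{smooth} and the transversality of $\Sigma$,
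\begin{align*}
\langle A\rangle^+_{\gamma,\eta}=r!\int_{P_\gamma}A\,\upsilon,
\end{align*}
where $P_\gamma\subset\cU/G$ is the smooth variety of equivariant stable pairs of type $\gamma$. Stable pairs have no automorphisms, so a fixed point of $P_\beta$ has a unique equivariant structure making its section invariant. Therefore $\bigsqcup_\gamma P_\gamma\to P_\beta^\bT$ is a bijection, and $P_\beta^\bT$ is a finite union of smooth components of constant type. It follows that the map is an isomorphism and that only finitely many $P_\gamma$ are nonempty.

The class $\upsilon$ is the weight of $P_\gamma$ in the Atiyah-Bott formula for $\int_{P_\beta}$, or for $\chi(P_\beta,\Lambda_{-y}\Omega)$. The latter equals $[P_\beta]$ because $\bT$ acts trivially on Hodge cohomology.
\end{proof}

\subsection{Crossing a wall.}
Let $\{1,\dots,r\}=I'\sqcup I''$ with $I'\neq\emptyset$. Let $\eta$ lie on the wall $\eta(I')=0$ and on no other, with restrictions $\eta',\eta''$. Let $\eta^\pm$ be nearby parameters with $\pm\eta^\pm(I')>0$. For types $\gamma',\gamma''$ indexed by $I',I''$, consider on $X_{\gamma'}\times X_{\gamma''}$ the class
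\begin{align*}
\cN:=\chi(\cE')-\chi(\cE',\cE'')-\chi(\cE'',\cE').
\end{align*}
Scaling $\cE'$ by $e^u$ acts on $\cN$ with weights $\pm u$. Expanding the Euler classes of the $\hT$-fixed parts in $u^{-1}$ therefore defines $\Res_u(A\,\w(\cN))$ as an equivariant class on this product. It does not involve the scaling weight, and its formation commutes with restriction to split sheaves. By the K\"unneth formula we may apply a functional to each factor.

\begin{pro}\label{wall}
We have
\begin{align*}
\langle A\rangle^+_{\gamma,\eta^+}-\langle A\rangle^+_{\gamma,\eta^-}=\frac1c\sum_{\gamma'\oplus\gamma''=\gamma}\big(\langle-\rangle_{\gamma',\eta'}\otimes\langle-\rangle^+_{\gamma'',\eta''}\big)\Res_u\big(A\,\w(\cN)\big).
\end{align*}
Moreover, the framed functional vanishes for every parameter with negative sum.
\end{pro}
\begin{proof}
A residue vanishes unless $\xi$ lies in the cone of positive roots, and then $\xi$ has nonnegative sum on every final segment of the index set. The segment $\{1,\dots,r\}$ gives the last statement.

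Write $E=E'\oplus E''$ according to $I',I''$. The vector $\xi(E,\eta)$ is on a wall only if $\mu(E')=\mu$. In that case we apply lemma \ref{jumpJK} to the partition $I'\sqcup(I''\cup\{0\})$ and use
\begin{align*}
Z^+_E=c^{-1}Z_{E'}Z^+_{E''}\,\w(\cN).
\end{align*}
It remains to see that only balanced $E',E''$ contribute. By the remark on final segments, a nonzero term satisfies
\begin{align*}
\sum_{i\in I',\,d_i\geq n}(\mu-\mu(E_i))\geq0,\qquad\sum_{i\in I'',\,d_i\geq n}(\mu-\mu(E_i))\geq0
\end{align*}
for all $n$. The two sums add up to zero because $E$ is balanced, so both vanish.
\end{proof}

\begin{pro}\label{finite}
Let $0\neq\beta\in\cC$. Only finitely many types of class $\beta$ have a nonzero framed functional. Up to twisting, only finitely many have a nonzero unframed functional.
\end{pro}
\begin{proof}
We use induction on the rank. There are finitely many chambers. The framed statement holds in the positive one by proposition \ref{positive}, and in those with negative sum by proposition \ref{wall}. Any other chamber is reached from the positive one by crossing walls with $I''\neq\emptyset$.

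At such a wall, by (\ref{empty}) and induction, only finitely many $\gamma''$ contribute, and only finitely many $\gamma'$ up to twisting. For all but finitely many twists of $\gamma'$ the class $\w(\cN)$ is a power series, and the residue vanishes. This proves the framed statement.

Now let $\gamma$ have $X^{ss}_\gamma\neq\emptyset$. By (\ref{acyclic}) we can twist it so that $\max d_i=0$ and $n:=\rk\chi(\cE^{(0)})^\bT>0$. Then
\begin{align*}
c^{-1}\w(\chi(\cE))=\upsilon_0/e\big(\chi(\cE^{(0)})^\bT\big)
\end{align*}
for a unit $\upsilon_0\in\cH_\gamma$. Let $\bar a=\frac1r\sum a_i$, so that $\Res_u\big(\bar a^{n-1}/e(\chi(\cE^{(0)})^\bT)\big)=1$. Crossing the wall with $I''=\emptyset$ at the point $\theta$ gives
\begin{align*}
\langle A\rangle_{\gamma,\theta}=\big\langle A\,\upsilon_0^{-1}\bar a^{n-1}\big\rangle^+_{\gamma,\theta^+}.
\end{align*}
So the unframed statement follows from the framed one.
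\end{proof}

\subsection{Proof of the formulae.}
The finiteness statements are proposition \ref{finite}. We may therefore sum proposition \ref{wall} over all types of class $\beta\in\cC$. Fix $E',E''$ and consider
\begin{align*}
h(u):=\Phi\,\w(\cN)\quad\text{evaluated on }(E')^ae^u\oplus(E'')^a.
\end{align*}
Twisting $E'$ by a character of $\hT$ translates $u$ by the corresponding weight. Every pole of $h$ tends to such a weight as $a\to0$, modulo $2\pi i$ in (VW). Consequently
\begin{align}\label{allpoles}
\text{the sum of }\Res_u\text{ over all twists of }E'\text{ is the sum of all residues of }h.
\end{align}

\begin{proof}[Proof of theorem \ref{thmD}]
Here $h$ is rational, so (\ref{allpoles}) is the coefficient of $u^{-1}$ in its expansion at infinity. This coefficient is unchanged by translation, so we can use $v=v(\cE'e^u)$ as the variable. Then $\Phi$ is a polynomial in $v$, and the Euler classes expand as
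\begin{align*}
e(Fe^{\pm v})=\sum_jc_j(F)(\pm v)^{\rk F-j}.
\end{align*}
By Riemann-Roch and the K\"unneth decomposition of the diagonal, the coefficient of $v^{-1}$ is a finite sum $\sum_k\Phi'_k(\cE')\Phi''_k(\cE'')$. The factors are tautological, $\Phi'_k$ is normalized, and they depend only on $\Phi$ and the classes $\beta',\beta''$. Hence
\begin{align}\label{jumpD}
\sZ^+_{\eta^+}(\beta,\Phi)-\sZ^+_{\eta^-}(\beta,\Phi)=\sum_{\substack{\beta'+\beta''=\beta\\ \rk\beta'=|I'|}}\sum_k\sZ_{\eta'}(\beta',\Phi'_k)\,\sZ^+_{\eta''}(\beta'',\Phi''_k),
\end{align}
where $\beta',\beta''\in\cC$ by (\ref{empty}).

We show by induction on the rank that all framed and unframed sums lie in $\Q[\epsilon_1,\epsilon_2]$. For positive $\eta$ this follows from (\ref{pairs}), since $P_\beta$ is projective. By (\ref{jumpD}) and induction it holds for all $\eta$ with positive sum, and for the others the sum is zero. Finally let $\Phi$ be normalized, and cross the wall with $I''=\emptyset$ using the insertion $\Phi\,v^{\chi(\beta)-1}$. The coefficient of $v^{-1}$ is then $\Phi$, so
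\begin{align}\label{last}
\sZ_\theta(\beta,\Phi)=\sZ^+_{\theta^+}\big(\beta,\Phi\,v^{\chi(\beta)-1}\big).
\end{align}
This completes the induction.

If all semistable sheaves of class $\alpha$ are stable, then $\cC=\{0,\alpha\}$ and the walls with $I''\neq\emptyset$ contribute nothing. From (\ref{pairs}) and (\ref{last}) we get
\begin{align*}
\sZ_\theta(\alpha,\Phi)=r!\int_{P_\alpha}\Phi\,v^{\chi(\alpha)-1}=r!\int_M\Phi,
\end{align*}
because $P_\alpha\to M$ is a $\PP^{\chi(\alpha)-1}$-bundle and $v$ is the hyperplane class on its fibres.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmVW}]
Now $h$ is a rational function of $e^u$. Each factor of $\w$ tends to $1$ as $w\to+\infty$ and to $y$ as $w\to-\infty$. By the residue theorem, (\ref{allpoles}) equals
\begin{align*}
h(+\infty)-h(-\infty)=y^{-\chi(\beta',\beta'')}-y^{\chi(\beta')-\chi(\beta'',\beta')}.
\end{align*}
Put $q_\beta:=(1-y^{\chi(\beta)})/(1-y)$. Since the Euler form is symmetric on $\cC$,
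\begin{align*}
\sZ^+_{\eta^+}(\beta,1)-\sZ^+_{\eta^-}(\beta,1)=\sum_{\substack{\beta'+\beta''=\beta\\ \rk\beta'=|I'|}}y^{-\chi(\beta',\beta'')}q_{\beta'}\,\sZ_{\eta'}(\beta',1)\,\sZ^+_{\eta''}(\beta'',1).
\end{align*}
Move $\theta$ inside its chamber so that distinct subsets have distinct averages $\bar\theta_I$. Follow the line $\theta+t(1,\dots,1)$ from $t\gg0$ to $t\ll0$. It meets the wall of $I$ at $t=-\bar\theta_I$. After each crossing, treat the remaining framed factor in the same way. This produces the ordered set partitions of $\{1,\dots,r\}$ with increasing averages, hence each unordered set partition exactly once. By (\ref{pairs}),
\begin{align}\label{partition}
r!\,[P_\beta]=\sum_{\{I_1,\dots,I_k\}}\ \sum_{\substack{\beta_1+\dots+\beta_k=\beta\\ \rk\beta_j=|I_j|}}y^{-\sum_{i<j}\chi(\beta_i,\beta_j)}\prod_jq_{\beta_j}\,\sZ_{\theta|_{I_j}-\bar\theta_{I_j}}(\beta_j,1).
\end{align}

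We compute $[P_\beta]$ a second time, as in \cite{JoyceSong}. The stack of semistable sheaves with an arbitrary section has invariant $y^{\chi(\beta)}[\mathfrak M_\beta]$. The smallest saturated subsheaf of slope $\mu$ containing the section is a stable pair, or zero. The quotient is semistable, and by (\ref{ext2}) the extensions contribute $y^{-\chi(\beta'',\beta')}$. Therefore, in the algebra of section \ref{VWdef},
\begin{align*}
\sum_\beta y^{\chi(\beta)}[\mathfrak M_\beta]x^\beta=\Big(\sum_\beta[P_\beta]x^\beta\Big)\Big(\sum_\beta[\mathfrak M_\beta]x^\beta\Big).
\end{align*}
By (\ref{defOmega}) this says that
\begin{align*}
\sum_\beta[P_\beta]x^\beta=\exp\Big(\sum_{\beta\neq0}q_\beta\,\overline\Omega(\beta)\,x^\beta\Big).
\end{align*}
Expanding the exponential gives (\ref{partition}) with $|I_j|!\,\overline\Omega(\beta_j)$ in place of each residue sum. By induction on the rank, the terms with $k\geq2$ agree in the two identities. So the terms with $k=1$ agree as well, and $q_\beta\neq0$ gives $\sZ_\theta(\beta,1)=r!\,\overline\Omega(\beta)$.
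\end{proof}

\section{Examples.}\label{examples}
\subsection{The mass pole in rank two.}
A balanced split sheaf of rank two with $d_1\neq d_2$ has two summands of slope $\mu$. Twist it so that $\min d_i=0$. Then $Z_E$ has a pole only if $\chi(E^{(0)},E^{(1)})^\bT>0$. By (\ref{ext2}) this requires a nonzero equivariant map $E^{(0)}\to E^{(1)}$. The slopes are equal and $J$ is ample, so the two fluxes must coincide. Exactly one ordering of the summands is selected by $\theta$.

Thus the correction to the residues at the origin is one half of the residue of the zero-flux integrand at $e^{a_2-a_1}=y$, and it is present only when $c_1$ is even. This is the prescription of \cite{KPT2}. The balancing condition removes the other mass poles, some of which are excluded there by hand.

\subsection{Example: the projective plane.}
Take $S=\PP^2$, $r=2$ and $c_1=0$, and write $a=a_2-a_1$.

For $c_2=0$ the only semistable sheaf is $\cO^{\oplus2}$, and (\ref{defOmega}) gives $\overline\Omega=-1/(2y(1+y))$. The mass pole $E=(\cO,\cO y)$ accounts for all of it:
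\begin{align*}
\frac12\Res_{a=0}\frac{(1-ye^a)(1-y^{-1}e^{-a})}{(1-y)(1-y^2e^a)(1-e^{-a})}=-\frac{1}{2y(1+y)}.
\end{align*}

For $c_2=1$ there is no Gieseker semistable sheaf and $\overline\Omega=0$. Let $x$ be a fixed point with tangent space $T_x$, and put $\kappa=\det T_x^\vee$. For $E=(\mathcal I_x,\cO y)$ we have
\begin{align*}
2-\chi(E^a,E^a)=T_x-ye^a+y\kappa^{-1}e^a,\qquad\Res_{a=0}Z_E=-\w(T_x)\,\frac{1-\kappa}{y-\kappa}.
\end{align*}
On the other hand, the locally free extension of $\mathcal I_x$ by $\cO$ has a type with $X_\gamma=(\PP^1)^3$, whose three filtrations have jumps of lengths $1,1,2$. Its eight split sheaves have residues $\pm\w(T_x-\kappa)$, and the selected signs add up to $1$. Since $\w(-\kappa)=(1-\kappa)/(y-\kappa)$, this type cancels the mass pole exactly, with all its dependence on $\epsilon_1,\epsilon_2$.

\end{document}
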